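\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\hat}{\widehat}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Actions of diffeomorphism groups on uniformly convex Banach spaces}
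\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a closed connected manifold $M$ of dimension at least two, we prove that
every continuous action of $\Diff(M)_0$ by affine isometries on a
\emph{uniformly convex} Banach space has a fixed point. The distance to the
fixed point set is bounded by a multiple of the displacement under a
\emph{finite} set of diffeomorphisms. The statement is false for the circle,
and it is false for reflexive spaces. Along the way, we obtain a negative answer
to a question of G.~Yu for each individual manifold of dimension at least two:
every such manifold carries a finitely generated group of diffeomorphisms
with no proper affine isometric action on a uniformly convex Banach space.
\end{abstract}

\tableofcontents

\section*{Introduction}

A topological group $G$ has \emph{property} $\mathrm{F}_E$ for a Banach space
$E$ if each of its continuous actions on $E$ by affine isometries has a fixed
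point. For Hilbert spaces and second countable locally compact groups, this is
Kazhdan's property~(T). To require $\mathrm{F}_E$ for \emph{all} uniformly
convex $E$ is much more restrictive. For example, the Kazhdan groups
$\mathrm{Sp}(n,1)$, $n\geq 2$, act properly on $L^p$-spaces for large~$p$.
Bader, Furman, Gelander and Monod conjectured that simple algebraic groups of
rank at least two over local fields, and their lattices, satisfy this stronger
requirement (\cite[Conj.~1.6]{BFGM07}). The non-archimedean case is due to
Lafforgue and Liao (\cite{La09,Li14}). The real case was settled by Oppenheim
for $\SL_n(\R)$, $n\geq 4$ (\cite{Op23}), and by de~Laat and de~la~Salle in
general (\cite{LS23}).

This paper solves the corresponding problem for the identity component
$\Diff(M)_0$ of the diffeomorphism group of a closed manifold. This group has
unbounded continuous length functions, such as the logarithm of the
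bi-Lipschitz constant, so its orbits have no formal reason to be bounded.
Indeed, the group of the circle has an action on a Hilbert space without fixed
points, which is the basis of Navas' theorem on Kazhdan groups acting on
$\bS^1$ (\cite{Na02}). In higher dimensions, the proofs for algebraic groups
do not apply. They rest on configurations of root subgroups which a general
manifold does not provide. Nor can one place a rigid group in a chart: by
Thurston's Stability Theorem (\cite{Th74b}), every nontrivial finitely generated
subgroup of $\Diff_c(\R^n)$ maps onto~$\Z$.

We prove two theorems, a global one and a local one.
\begin{itemize}
\item If $M$ is closed, connected and of dimension at least two, then
$\Diff(M)_0$ has property $\mathrm{F}_E$ for every uniformly convex~$E$.
Moreover, there is a finite set $S_M\subseteq\Diff(M)_0$ such that every
$x\in E$ lies within distance $C\max_{s\in S_M}\|sx-x\|$ of a fixed point,
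where $C$ depends only on $M$ and the modulus of convexity
(Theorem~\ref{main}).
\item For $n\geq 2$, there are a finitely generated group
$\Gamma\subseteq\Diff_c(\R^n)$ and an infinite subgroup $\Gamma_0$ such that
$\Gamma_0$ has a fixed point in every affine isometric action of the
\emph{discrete} group $\Gamma$ on a uniformly convex space
(Theorem~\ref{local}).
\end{itemize}
The second result bears on a question of Yu (\cite[Question~47]{No13}), who
asked whether finitely generated groups of diffeomorphisms of a closed manifold
act properly on uniformly convex spaces. The theorems quoted above give a
negative answer for those manifolds on which a higher rank lattice acts
faithfully. We obtain it for all manifolds of dimension at least two.

We know of no fixed point theorem for $\Diff(M)_0$ on general uniformly convex
spaces in the literature. The closest result for groups of a similar local
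nature is the recent theorem of Fournier-Facio, Sauer and Schesler that the
Brin--Thompson groups $nV$ have property~(T) for large $n$ (\cite{FSS26}). It
concerns Hilbert spaces and transformations of a Cantor set. Our proofs use
neither this result nor the theorems on algebraic groups.

The paper is organised as follows. Section~\ref{sec:prelim} recalls two standard
tools, the product formula for flows and the mean ergodic projection. In
Section~\ref{sec:group}, we construct a countable group $N\subseteq\Diff_c(\R^n)$
from diffeomorphisms in one variable and integral linear maps. It admits an
injective endomorphism whose image lies in a finitely generated subgroup. This
self-similarity comes from the smooth model of Thompson's group due to Ghys and
Sergiescu (\cite{GS87}).

Section~\ref{sec:loc} is the core of the argument. Given an action of $N$ on $E$
and a compact set $K\subseteq\R^n$, we average over the elements that fix $K$
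pointwise and obtain a seminorm $p_K$ on $E$. Averaging over a commuting
subgroup is a familiar device in the study of product groups
(\cite{Sh00,Ro12,BRS14}). Here it lets translations and dilations of $\R^n$ act
on the completion of $E$ with respect to all the~$p_K$. Uniform convexity
implies that an average of two dilations in a single coordinate has a unique
fixed point in this completion. Since different coordinates commute, that point
is fixed by $N$ as soon as $n\geq 2$. This produces almost fixed points in $E$
(Theorem~\ref{almost}).

In Section~\ref{sec:fix}, we make this statement uniform by a rescaling argument
of the kind used by Shalom (\cite{Sh00}). Self-similarity allows us to iterate,
and the iteration converges to a point fixed by $\Gamma_0$. In
Section~\ref{sec:main}, we glue these local fixed points over $M$.
Section~\ref{sec:appl} contains applications, together with examples showing
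that the hypotheses are needed.

\subsection*{Notation and terminology}

Manifolds and diffeomorphisms are $C^\infty$, and Banach spaces are real. An
\emph{action} on a Banach space $E$ is an action by affine isometries, unless
stated otherwise. We write it as $(g,x)\mapsto gx$ and denote its linear part by
$\pi$, so that $gx-gy=\pi(g)(x-y)$. It is \emph{continuous} if its orbit maps
are. For a finite set $S$ of group elements, we put
\[ \disp_S(x):=\max_{s\in S}\|sx-x\|. \]
Commutators are $[g,h]=ghg^{-1}h^{-1}$. A \emph{box} in $\R^n$ is a product of
$n$ compact intervals of positive length. We write $\Diff_c(\R^n)$ for the group
of compactly supported diffeomorphisms, and $\Diff_c(\R^n)_0$ for the subgroup
of those joined to the identity by a compactly supported isotopy.

\section{Flows and averages}\label{sec:prelim}

In this section, we collect the known facts that we need on diffeomorphism
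groups and on isometric representations.

\subsection{Closed subgroups of diffeomorphism groups}

Let $M$ be a closed connected manifold. We give $\Diff(M)$ and its Lie algebra
$\Vect(M)$ the $C^\infty$-topology. The group $\Diff(M)_0$ is simple
(\cite{Th74a}), so it is generated by the flows $\exp(tX)$, $X\in\Vect(M)$.

\begin{Lemma}{\rm(Flows in a closed subgroup)}\label{flows}
Let $H\subseteq\Diff(M)_0$ be a closed subgroup. Then
$\fh:=\{X\in\Vect(M) : \exp(\R X)\subseteq H\}$ is a closed linear subspace. It
contains $\gamma'(0)$ for every smooth curve $\gamma$ with values in $H$ and
$\gamma(0)=\id$.
\end{Lemma}

\begin{proof}
If $\gamma'(0)=X$, then $\gamma(t/m)^m\to\exp(tX)$ as $m\to\infty$. Uniform
convergence is the classical convergence theorem for consistent one-step methods
(cf.\ \cite[\S4.1]{AMR88}). The same theorem, applied to the prolongation of
$\gamma$ to the bundle of $k$-jets of charts, gives convergence in $C^k$ for
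every $k$. This proves the second assertion. Applying it to
$\gamma(t)=\exp(tX)\exp(tY)$ shows that $\fh$ is a linear subspace. It is closed
because $\exp$ is continuous.
\end{proof}

\subsection{Uniformly convex spaces}

\begin{Definition}(Modulus of convexity)
A Banach space $E$ is \emph{uniformly convex with modulus}
$\eta\colon(0,2]\to(0,1]$ if
\[ \|v\|,\|w\|\leq 1,\quad \|v-w\|\geq\eps
\quad\Longrightarrow\quad \|\tfrac12(v+w)\|\leq 1-\eta(\eps). \]
\end{Definition}

Such a space is reflexive, and each nonempty closed convex subset has a unique
point nearest to a given one. An ultraproduct of spaces with a common modulus is
again uniformly convex. The next lemma goes back to Alaoglu and Birkhoff
(\cite{AB40}; see also \cite{BRS14}).

\begin{Lemma}{\rm(Mean ergodic projection)}\label{ergodic}
Let $\pi$ be a linear isometric representation of a group $H$ on a uniformly
convex space $E$. Let $E^H$ be the space of invariant vectors, and $E_0$ the
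closed span of the vectors $\pi(h)v-v$. Then $E=E^H\oplus E_0$, and the
corresponding projection $P_H$ onto $E^H$ has norm at most~$1$. For
$v_1,\ldots,v_m\in E$ and $\eps>0$, there is a finitely supported probability
measure $\mu$ on $H$ with $\|\pi(\mu)v_j-P_Hv_j\|<\eps$ for all~$j$.
\end{Lemma}

\begin{proof}
The vector of least norm in the closed convex hull of $\pi(H)v$ is invariant,
and it differs from $v$ by an element of $E_0$. If $0\neq w\in E^H$, then the
functionals of norm one that take the value $\|w\|$ at $w$ form a weakly compact
convex invariant set. By the Ryll-Nardzewski Theorem, one of them is invariant.
It vanishes on $E_0$, so $w\notin E_0$. This gives the decomposition, the norm
bound, and the last assertion for $m=1$. If $\mu$ works for
$v_1,\ldots,v_{m-1}$ and $\nu$ works for $\pi(\mu)v_m$, then $\nu*\mu$ works for
$v_1,\ldots,v_m$.
\end{proof}

For subgroups $H'\subseteq H$ of a group represented on $E$, and for any element
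$g$ of that group, the definition of $P_H$ gives
\begin{equation}\label{eq:proj}
P_HP_{H'}=P_H,\qquad P_H\pi(h)=P_H\quad(h\in H),\qquad
\pi(g)P_H\pi(g)^{-1}=P_{gHg^{-1}}.
\end{equation}

\section{A self-similar group of diffeomorphisms}\label{sec:group}

From now on, we fix $n\geq 2$. The purpose of this section is to construct the
group $N$. No Banach spaces are involved.

\subsection{Diffeomorphisms in one variable}

We write $\tau(t):=t+1$ and $a(t):=2t$ for $t\in\R$.

\begin{Proposition}{\rm(A self-similar group on the line)}\label{line}
There are a group $\Lambda$ of increasing diffeomorphisms of $\R$ with a finite
generating set $\Sigma$, and a smooth increasing embedding $\phi\colon\R\to\R$,
with the following properties.
\begin{itemize}
\item[\rm(i)] The set $\Sigma$ contains $\tau$ and $a$, and each of its other
elements is the identity near $+\infty$ or near $-\infty$. It contains compactly
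supported elements $h$ and $k$ which agree near $0$ with $\tau$ and $a$,
respectively.
\item[\rm(ii)] If $J,J',J''$ are compact intervals and $J$ lies in the interior
of $J'$, then some $\lambda\in\Lambda$ is the identity on $J$ and satisfies
$\lambda(J')\supseteq J''$.
\item[\rm(iii)] The map $\phi$ has bounded image and is the identity on an
interval $(-r,r)$. On every compact interval, it agrees with an element
of~$\Lambda$.
\item[\rm(iv)] For each $\lambda\in\Sigma$, there is a $\lambda'\in\Lambda$ with
$\lambda'\circ\phi=\phi\circ\lambda$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $T$ be Thompson's group of dyadic piecewise linear homeomorphisms of
$\R/\Z$. By \cite{GS87}, it is topologically conjugate to a group of smooth
diffeomorphisms. We give the circle a smooth structure for which $T$ acts
smoothly. Let $I=[0,\frac12]$, and let $F\subseteq T$ be the subgroup of elements
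supported in $I$. We use two standard facts from \cite{CFP96}. First, any two
intervals with dyadic endpoints are related by a dyadic piecewise linear
homeomorphism. Second, $F$ is generated by two elements, each of which is the
identity near one endpoint of $I$ (they are $B$ and $AB^{-1}$ in the notation of
that paper).

By the first fact, there is a $\theta\in T$ which maps $I$ into its interior and
is the identity near $\frac14$. Identify $I$ with
$[-\frac\pi2,\frac\pi2]$ by an increasing diffeomorphism sending $\frac14$ to
$0$, and identify the interior of the latter interval with $\R$ by the tangent
function. Let $\phi$ be the restriction of $\theta$ to this copy of $\R$. The
first fact shows that (ii) and (iii) hold with $F$ in place of~$\Lambda$.

The maps $\tau$ and $a$ are projective transformations fixing $\infty$, so they
extend to diffeomorphisms of $I$. Hence $\theta\tau\theta^{-1}$ and
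$\theta a\theta^{-1}$ are diffeomorphisms of the compact interval
$\theta(I)\subseteq\R$. Extend them to $\tau',a'\in\Diff_c(\R)$. Choose any
$h,k\in\Diff_c(\R)$ with the germs required in (i). Let $\Sigma$ consist of
$\tau,a,\tau',a',h,k$ and the two generators of $F$.

Only (iv) remains to be checked. For $\tau$ and $a$, it holds by construction.
For $\lambda\in F$, take $\lambda'=\theta\lambda\theta^{-1}\in F$. If $\lambda$
has compact support, take $\lambda'=f\lambda f^{-1}$, where $f\in F$ agrees with
$\phi$ on an interval containing $\supp\lambda$.
\end{proof}

\subsection{Cutting off}

For $\lambda\in\Lambda$, let $\lambda_i\in\Diff(\R^n)$ apply $\lambda$ to the
$i$-th coordinate and leave the others unchanged. For $i\neq j$, let
$e_{ij}\in\SL_n(\Z)$ replace $x_i$ by $x_i+x_j$. We put
\[ \Delta:=\Lambda^n,\qquad \Pi:=\langle\Delta,\SL_n(\Z)\rangle,\qquad
\Pi_c:=\Pi\cap\Diff_c(\R^n). \]
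The following two proofs use the standard displacement trick for commutators
(cf.\ \cite{Ep70}).

\begin{Lemma}{\rm(Compactly supported dilations)}\label{cutoff}
For each $i$, there is a $c_i\in\Pi_c$ which changes only the $i$-th coordinate
and agrees with $a_i$ near~$0$.
\end{Lemma}

\begin{proof}
The function $f(t):=h(t)-t$ has compact support and equals $1$ near $0$. For
$j\neq i$, the element $u_j:=e_{ij}^{-1}h_j^{-1}e_{ij}h_j$ of $\Pi$ replaces
$x_i$ by $x_i+f(x_j)$.

Suppose that $g\in\Pi$ changes only the $i$-th coordinate and agrees with $a_i$
near $0$, and that $x_i$ is bounded on $\supp g$. An example is $g=k_i$. Consider
\[ g':=[g,u_j^m]=g\cdot(u_j^mg^{-1}u_j^{-m}). \]
For large $m$, we have $u_j^{-m}(0)\notin\supp g$, so $g'$ agrees with $a_i$ near
$0$. It changes only the $i$-th coordinate, and each coordinate that is bounded
on $\supp g$ is bounded on $\supp g'$. The set $\{f(x_j)=0\}$ is preserved by $g$
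and fixed pointwise by $u_j$, hence also by $g'$. Thus $x_j$ is bounded on
$\supp g'$ as well. Performing this step once for each $j\neq i$ yields~$c_i$.
\end{proof}

Fix $m$ so large that $\tau_i^{-m}(0)\notin\supp c_i$ for all $i$. Then
$[c_i,\tau_i^m]$ agrees with $a_i$ near $0$. Since
$a_ie_{ij}a_i^{-1}=e_{ij}^2$, the commutator $[c_i,e_{ij}]$ agrees with $e_{ij}$
near~$0$.

\begin{Definition}(The group $N$ and its local closure)\label{defN}
Let $D\subseteq\Pi_c$ be the finite set of all $[c_i,\tau_i^m]$ and
$[c_i,e_{ij}]$, and put
\[ N:=\langle\gamma d\gamma^{-1} : \gamma\in\Delta,\ d\in D\rangle\subseteq\Pi_c. \]
We write $N^\loc$ for the set of those $g\in\Diff(\R^n)$ which agree on every
compact set with some element of~$N$.
\end{Definition}

The set $N^\loc$ is a group normalised by $\Delta$. Note that the conjugate
$gug^{-1}$ depends only on $u$ and on the restriction of $g$ to $\supp u$. The
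linear isotopy from $\id$ to $c_i$ shows that $c_i\in\Diff_c(\R^n)_0$, and
therefore $N\subseteq\Diff_c(\R^n)_0$.

\begin{Proposition}{\rm(Local realisation and perfectness)}\label{locinner}
We have $\Pi\subseteq N^\loc$, and $N$ is perfect.
\end{Proposition}

\begin{proof}
Conjugating the elements of $D$ by the homotheties $x\mapsto 2^\ell x$, which lie
in $\Delta$, shows that $a_i,e_{ij}\in N^\loc$. As $\Delta$ normalises $N^\loc$,
it follows that
\[ \tau_i=a_i\cdot(\tau_ia_i^{-1}\tau_i^{-1})\in N^\loc. \]
Let $\lambda\in\Sigma$ be the identity near one end of $\R$. Then
$[\lambda_i,\tau_i^\ell]\in N^\loc$ for all $\ell\in\Z$. On a given compact set,
this element agrees with $\lambda_i$ if $\ell$ has large absolute value and the
appropriate sign. Hence $\lambda_i\in N^\loc$, and $N^\loc$ contains a set of
generators of~$\Pi$.

Every element of $D$ has the form $[c,g]$ with $c\in\Pi_c$ and $g\in\Pi$. Choose
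$g'\in N$ agreeing with $g$ on $\supp c$, and then $c'\in N$ agreeing with $c$ on
$\supp g'$. We find $[c,g]=[c,g']=[c',g']$. Since $\Delta$ normalises $[N,N]$,
this proves $N=[N,N]$.
\end{proof}

\subsection{Self-similarity}

Let $\Phi:=\phi\times\cdots\times\phi\colon\R^n\to\R^n$. For
$g\in\Diff_c(\R^n)$, define $\sigma(g)$ to be $\Phi g\Phi^{-1}$ on $\Phi(\R^n)$
and the identity elsewhere. Then $\sigma$ is an endomorphism of $\Diff_c(\R^n)$.
It fixes each element supported in the cube $B:=(-r,r)^n$.

\begin{Proposition}{\rm(Self-similarity of $N$)}\label{selfsim}
There is a finite set $S\subseteq N$ with $\sigma(N)\subseteq\langle S\rangle$.
\end{Proposition}

\begin{proof}
For $g\in N$, Proposition~\ref{line}(iii) provides a $\gamma\in\Delta$ that agrees
with $\Phi$ on $\supp g$. Thus $\sigma(g)=\gamma g\gamma^{-1}\in N$.

For $\lambda\in\Sigma$, let $\lambda'$ be as in Proposition~\ref{line}(iv). Since
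$\Phi(\R^n)$ is bounded, there is an $s_{\lambda,i}\in N$ which agrees with
$\lambda'_i$ on this set. Then $s_{\lambda,i}\circ\Phi=\Phi\circ\lambda_i$, so
that
\[ s_{\lambda,i}^{\pm1}\,\sigma(g)\,s_{\lambda,i}^{\mp1}
=\sigma(\lambda_i^{\pm1}g\lambda_i^{\mp1})\quad\mbox{for}\quad g\in N. \]
The $\lambda_i$ generate $\Delta$. We may therefore take $S$ to consist of
$\sigma(D)$ and the~$s_{\lambda,i}$.
\end{proof}

\section{Localisation of affine actions}\label{sec:loc}

This section is devoted to the proof that every action of $N$ on a uniformly
convex space has almost fixed points. The group $N$ is regarded as discrete.

Let $N$ act on a space $E$ with modulus $\eta$, and decompose $E=E^N\oplus E_0$
under the linear part $\pi$ as in Lemma~\ref{ergodic}. The map
$g\mapsto P_N(g0)$ is a homomorphism from $N$ to $E^N$. It vanishes because $N$
is perfect, so the action preserves $E_0$. In looking for almost fixed points, we
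may replace $E$ by $E_0$. Throughout this section, we thus assume
\begin{equation}\label{eq:noinv}
E^N=\{0\}.
\end{equation}

\subsection{Local seminorms}

\begin{Definition}(Local seminorms)
For a compact set $K\subseteq\R^n$, put
\[ N_K:=\{g\in N : \supp g\subseteq K\},\qquad N^K:=\{g\in N : g|_K=\id\}, \]
and define $Q_K:=P_{N^K}$ and $p_K(v):=\|Q_Kv\|$.
\end{Definition}

The groups $N_K$ and $N^K$ commute. For $K\subseteq K'$, formula
\eqref{eq:proj} gives $Q_K=Q_KQ_{K'}$, whence $p_K\leq p_{K'}$. It also gives
\begin{equation}\label{eq:cov}
p_K(gx-gy)=p_{g^{-1}K}(x-y)
\end{equation}
for $g\in N$ and $x,y\in E$.

\begin{Lemma}{\rm(Locality)}\label{locality}
Let the compact set $K$ lie in the interior of a box~$K'$.
\begin{itemize}
\item[\rm(i)] If $v\in E$ is invariant under $\pi(N_{K'})$, then $Q_Kv=0$.
\item[\rm(ii)] If $g\in N^{K'}$, then $p_K(gx-x)=0$ for all $x\in E$.
\end{itemize}
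\end{Lemma}

\begin{proof}
Enlarging $K$, we may assume that it is a box.

(i) By Proposition~\ref{line}(ii), some element of $\Delta$ is the identity on $K$
and maps $K'$ onto a set containing $[-m,m]^n$. By Proposition~\ref{locinner}, it
agrees on $K'$ with some $g_m\in N$. Then $g_m\in N^K$, and $\pi(g_m)v$ is
invariant under all elements of $N$ supported in $[-m,m]^n$. Since $E$ is
reflexive, the bounded sequence $\pi(g_m)v$ has a weak cluster point. This point
is $N$-invariant, hence zero by \eqref{eq:noinv}. As $Q_K\pi(g_m)v=Q_Kv$ for all
$m$, we conclude that $Q_Kv=0$.

(ii) Every $u\in N_{K'}$ commutes with $g$, so
\[ (\pi(u)-1)(gx-x)=(\pi(g)-1)(ux-x). \]
The projection $Q_{K'}$ annihilates the right hand side and commutes with
$\pi(u)$. Hence $Q_{K'}(gx-x)$ is invariant under $\pi(N_{K'})$, and (i) applies
to it.
\end{proof}

The next lemma says that a vector cannot be large on many disjoint boxes. Its
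proof is an elementary form of the martingale estimates in uniformly convex
spaces (cf.\ \cite{Pi75}).

\begin{Lemma}{\rm(Disjoint boxes)}\label{boxes}
Let $K_1,\ldots,K_m$ be pairwise disjoint boxes contained in a compact set $K$.
With $A:=8/\eta(\frac14)$, we have
\begin{equation}\label{eq:boxes}
\sum_{j=1}^m p_{K_j}(v)\leq\Big(\frac m4+A\Big)\,p_K(v)
\quad\mbox{for}\quad v\in E.
\end{equation}
\end{Lemma}

\begin{proof}
Neither side changes if $v$ is replaced by $Q_Kv$, so we may assume
$\|v\|=p_K(v)=1$. Choose pairwise disjoint boxes $K_j'$ containing $K_j$ in their
interiors, and let $P_j$ be the projection of Lemma~\ref{ergodic} for the group
$N_{K_j'}$. Lemma~\ref{locality}(i) gives $Q_{K_j}P_j=0$. For $i\neq j$, we have
$N_{K_i'}\subseteq N^{K_j}$, and hence $Q_{K_j}P_i=Q_{K_j}$.

Put $v_0:=v$ and $v_j:=P_jv_{j-1}$. Then $Q_{K_j}v=Q_{K_j}(v_{j-1}-v_j)$, so that
\[ p_{K_j}(v)\leq\|v_{j-1}-v_j\|. \]
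Suppose that $p_{K_j}(v)\geq\frac14$. Since $\|v_j\|\leq\|v_{j-1}\|\leq1$, we have
$\|v_{j-1}\|\geq\frac18$, and uniform convexity yields
\[ \|v_j\|=\big\|P_j\big(\tfrac12(v_{j-1}+v_j)\big)\big\|
\leq\big(1-\eta(\tfrac14)\big)\|v_{j-1}\|\leq\|v_{j-1}\|-\frac1A. \]
This can occur for at most $A$ indices $j$. Each of these contributes at most $1$
to the sum, and every other index contributes at most~$\frac14$.
\end{proof}

\subsection{The completed action}

Let $\hat E$ be the Hausdorff completion of $E$ with respect to the seminorms
$p_K$. The canonical map $E\to\hat E$ has dense image, but it need not be
injective. By \eqref{eq:cov}, the group $N$ acts on $\hat E$ by continuous affine
maps. Lemma~\ref{locality}(ii) and the inequality \eqref{eq:boxes} extend to
$\hat E$ by continuity.

\begin{Proposition}{\rm(Extension to the local closure)}\label{extend}
The action of $N$ on $\hat E$ extends to an action of $N^\loc$ by affine maps,
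and \eqref{eq:cov} holds for all $g\in N^\loc$ and $x,y\in\hat E$.
\end{Proposition}

\begin{proof}
Say that a sequence $(g_m)$ in $N$ \emph{approximates} $g\in N^\loc$ if, on each
compact set, $g_m=g$ for large $m$. In this case, $(g_m^{-1})$ approximates
$g^{-1}$. For every box $K'$, we thus have $g_\ell g_m^{-1}\in N^{K'}$ for large
$\ell$ and $m$. Lemma~\ref{locality}(ii), applied at the point $g_mx$, shows that
for each $K$,
\[ p_K(g_\ell x-g_mx)=0\quad\mbox{for large }\ell,m. \]
Hence $gx:=\lim g_mx$ exists in $\hat E$. Interlacing two approximating sequences
shows that the limit does not depend on their choice. The map $x\mapsto gx$ is
affine, and it satisfies \eqref{eq:cov} because $g_m^{-1}K=g^{-1}K$ for
large~$m$.

If $(u_m)$ approximates $u$, then $(g_mu_m)$ approximates $gu$. For large $m$, we
have
\[ p_K\big(g_mu_mx-g_m(ux)\big)=p_{g^{-1}K}(u_mx-ux)=0, \]
which proves $(gu)x=g(ux)$.
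\end{proof}

In particular, $\Pi$ acts on $\hat E$. The following proposition is the reason
for passing to the completion.

\begin{Proposition}{\rm(A fixed point in the completion)}\label{hatfix}
The group $\Pi$ fixes a point of~$\hat E$.
\end{Proposition}

\begin{proof}
For an integer $R\geq1$, let $K(R):=[-R,R]^n$ and $p_R:=p_{K(R)}$. These seminorms
define the topology of $\hat E$.

\emph{Step 1: one coordinate.} Consider the continuous affine map
\[ T_i\colon\hat E\to\hat E,\qquad T_ix:=\tfrac12\big(a_ix+\tau_i^{-1}a_ix\big). \]
From $a\tau=\tau^2a$, we obtain by induction
\[ T_i^\ell x=2^{-\ell}\sum_{j=0}^{2^\ell-1}\tau_i^{-j}a_i^\ell x. \]
Let $K_j$ be the preimage of $K(R)$ under $\tau_i^{-j}a_i^\ell$. This box has
$i$-th side $2^{-\ell}[j-R,j+R]\subseteq[-R,R]$, and its other sides are
$[-R,R]$. Thus $K_j\subseteq K(R)$, and \eqref{eq:cov} shows that $T_i$ is
$1$-Lipschitz for $p_R$. Boxes whose indices are distinct and congruent modulo
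$2R+1$ are disjoint. Applying \eqref{eq:boxes} to each residue class, we find
\[ p_R(T_i^\ell x-T_i^\ell y)\leq2^{-\ell}\sum_jp_{K_j}(x-y)
\leq\Big(\frac14+\frac{(2R+1)A}{2^\ell}\Big)p_R(x-y). \]
So for each $R$, some power of $T_i$ is $\frac12$-Lipschitz for $p_R$. It follows
that $p_R(T_i^{\ell+1}x-T_i^\ell x)$ decays geometrically in $\ell$ for every $R$.
Hence $T_i^\ell x$ converges to a fixed point $z_i$ of $T_i$. The same estimate
shows that $T_i$ has no other fixed point.

\emph{Step 2: the group $\Delta$.} For $j\neq i$ and $\lambda\in\Lambda$, the map
$\lambda_j$ commutes with $T_i$, so it fixes $z_i$. In particular, $T_jz_i=z_i$,
and therefore $z_j=z_i$. Call this common point $z$. Since $n\geq2$, each index
$j$ differs from some $i$. Thus $z$ is fixed by all of~$\Delta$.

\emph{Step 3: the group $\SL_n(\Z)$.} Let $L\subseteq\Delta$ be generated by the
integral translations and the homothety $x\mapsto2x$. Suppose that $z'$ is also
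fixed by $L$. By \eqref{eq:cov}, we have $p_{gK(R)}(z-z')=p_R(z-z')$ for all
$g\in L$. For every $m$, the box $K(R)$ contains $m$ disjoint boxes of the form
$gK(R)$, so \eqref{eq:boxes} gives
\[ m\,p_R(z-z')\leq\Big(\frac m4+A\Big)p_R(z-z'). \]
Taking $m$ large, we see that $z=z'$. Thus $z$ is the only fixed point of $L$.
Since $\SL_n(\Z)$ normalises $L$, it fixes~$z$.
\end{proof}

\subsection{Almost fixed points}

We now return from $\hat E$ to $E$ by one more average.

\begin{Theorem}{\rm(Almost fixed points for $N$)}\label{almost}
For every action of $N$ on a uniformly convex space $E$ and every finite set
$S'\subseteq N$, we have $\inf_{y\in E}\disp_{S'}(y)=0$.
\end{Theorem}

\begin{proof}
As explained above, we may assume \eqref{eq:noinv}. Since $N\subseteq\Pi$,
Proposition~\ref{hatfix} provides an $N$-fixed point $z\in\hat E$. Let $K$ be a box
with $S'\subseteq N_K$, let $\eps>0$, and choose $x\in E$ with $p_K(x-z)<\eps$.
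Every $s\in S'$ preserves $K$, so \eqref{eq:cov} gives
\[ \|Q_K(sx-x)\|\leq p_K(sx-sz)+p_K(z-x)<2\eps. \]
By Lemma~\ref{ergodic}, there is a finitely supported probability measure $\mu$
on $N^K$ such that $\|\pi(\mu)(sx-x)\|<3\eps$ for all $s\in S'$. Put
$y:=\sum_g\mu(g)\,gx$. As $S'$ commutes with $N^K$, we have
$sy-y=\pi(\mu)(sx-x)$, and hence $\disp_{S'}(y)<3\eps$.
\end{proof}

\section{Local fixed points}\label{sec:fix}

In this section, we turn almost fixed points into fixed points. With $S$ as in
Proposition~\ref{selfsim}, we put
\[ \Gamma:=\langle S\rangle,\qquad\Gamma_0:=\{g\in N : \supp g\subseteq B\}. \]
Then $\sigma(\Gamma)\subseteq\sigma(N)\subseteq\Gamma$. Since $\sigma$ fixes
$\Gamma_0$ pointwise, we also have $\Gamma_0\subseteq\Gamma$.

\subsection{The iteration}

\begin{Lemma}{\rm(Halving the displacement)}\label{halve}
For every modulus $\eta$, there is a constant $C$ with the following property.
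For each action of $\Gamma$ on a space $E$ with modulus $\eta$ and each $x\in E$,
there is a $y\in E$ with
\[ \|y-x\|\leq C\disp_S(x)\quad\mbox{and}\quad
\disp_{\sigma(S)}(y)\leq\tfrac12\disp_S(x). \]
\end{Lemma}

\begin{proof}
If $\disp_S(x)=0$, we can take $y=x$. Suppose that the assertion fails for every
$C=m\in\{1,2,\ldots\}$. After conjugating by translations and homotheties, we
obtain actions of $\Gamma$ on spaces $E_m$ with modulus $\eta$ such that
\[ \disp_S(0)=1\quad\mbox{and}\quad
\disp_{\sigma(S)}(y)>\tfrac12\quad\mbox{whenever}\quad\|y\|\leq m. \]
For $g\in\Gamma$, the norm of $g0\in E_m$ is at most the word length of $g$.
Therefore $\Gamma$ acts on the ultraproduct $E_\omega$ of the $E_m$ along a free
ultrafilter. This space is uniformly convex, and
$\disp_{\sigma(S)}\geq\frac12$ everywhere on it. Composing with
$\sigma\colon N\to\Gamma$, we obtain an action of $N$ on $E_\omega$ with
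$\disp_S\geq\frac12$ everywhere. This contradicts Theorem~\ref{almost}.
\end{proof}

\begin{Theorem}{\rm(Local fixed point theorem)}\label{local}
For every modulus $\eta$, there is a constant $C_0$ with the following property.
For each action of the discrete group $\Gamma$ on a space $E$ with modulus $\eta$
and each $x\in E$, there is a $\Gamma_0$-fixed point $x_\infty$ with
$\|x_\infty-x\|\leq C_0\disp_S(x)$.
\end{Theorem}

\begin{proof}
Put $x_0:=x$. Given $x_m$, apply Lemma~\ref{halve} to this point and to the action
composed with $\sigma^m\colon\Gamma\to\Gamma$, and call the resulting point
$x_{m+1}$. By induction,
\[ \disp_{\sigma^m(S)}(x_m)\leq2^{-m}\disp_S(x),\qquad
\|x_{m+1}-x_m\|\leq C2^{-m}\disp_S(x). \]
Thus $(x_m)$ converges to a point $x_\infty$ with
$\|x_\infty-x\|\leq2C\disp_S(x)$. Let $g\in\Gamma_0$ have word length $\ell$ with
respect to $S$. Then $g=\sigma^m(g)$ has word length at most $\ell$ with respect
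to $\sigma^m(S)$, so
\[ \|gx_m-x_m\|\leq\ell\,2^{-m}\disp_S(x). \]
In the limit, we obtain $gx_\infty=x_\infty$.
\end{proof}

\subsection{Density}

Although $\Gamma_0$ is countable, it suffices to control continuous actions on
the cube~$B$.

\begin{Proposition}{\rm(The closure of $\Gamma_0$)}\label{dense}
Regard $\R^n$ as an open subset of a closed connected manifold $M$. Then the
closure $H$ of $\Gamma_0$ in $\Diff(M)_0$ contains the flow of every vector field
with compact support in~$B$.
\end{Proposition}

\begin{proof}
Let $\fh$ be as in Lemma~\ref{flows}, and fix $i$. The set $D$ contains an element
$d\neq\id$ which changes only the $i$-th coordinate. Let $u$ be its $i$-th
component. Then $d_*\partial_i-\partial_i=\rho\,\partial_i$, where
$\rho\in C_c^\infty(\R^n)$ is given by $\rho\circ d=\partial_iu-1$. Since
$u-x_i$ has compact support, we have
\[ \int\rho=\int(\partial_iu-1)\,\partial_iu=\int(\partial_iu-1)^2>0. \]

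Let $f\in C_c^\infty(B)$. For $y\in\R^n$, let $d_{m,y}$ be the conjugate of $d$ by
the map $x\mapsto2^{-m}x+y$. If $m$ is large, then $d_{m,y}$ is supported in $B$
for all $y$ in a neighbourhood of $\supp f$. For such $y$ with dyadic coordinates,
the conjugating map lies in $\Delta$, so $d_{m,y}\in\Gamma_0$. By continuity,
$d_{m,y}\in H$ for all $y$ in this neighbourhood.

Let $b_i$ be the $i$-th standard basis vector. For $y\in\supp f$ and small $t$,
the smooth curve $t\mapsto d_{m,y}\,d_{m,y+tb_i}^{-1}$ lies in $H$. Its derivative
at $t=0$ is
\[ (d_{m,y})_*\partial_i-\partial_i=\rho\big(2^m(x-y)\big)\partial_i, \]
so this vector field belongs to $\fh$. As $\fh$ is a closed subspace, it also
contains
\[ \Big(\int f(y)\,2^{mn}\rho\big(2^m(x-y)\big)\,dy\Big)\partial_i. \]
For $m\to\infty$, these fields converge to $(\int\rho)f\partial_i$ in the
$C^\infty$-topology. Hence $f\partial_i\in\fh$ for all $f$ and $i$, and the
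assertion follows by linearity.
\end{proof}

\section{The main theorem}\label{sec:main}

It remains to pass from cubes to a closed connected manifold $M$. Consider a
continuous action of $\Diff(M)_0$ on $E$. For an open set $U\subseteq M$, we call
$y\in E$ \emph{$U$-fixed} if it is fixed by the flows of all vector fields with
compact support in $U$.

This is a local notion. Indeed, the stabiliser of $y$ is closed, so by
Lemma~\ref{flows}, the vector fields whose flows fix $y$ form a linear space. A
partition of unity then shows that a point which is $U_j$-fixed for a family of
open sets $U_j$ is $\bigcup_jU_j$-fixed.

The following lemma is a variant of Mautner's argument.

\begin{Lemma}{\rm(Hypersurfaces are removable)}\label{remove}
Let $O=(-1,1)^n$ be a chart of $M$, and let $O^\pm:=O\cap\{\pm x_n>0\}$. If $y$ is
$O^+$-fixed and $O^-$-fixed, then it is $O$-fixed.
\end{Lemma}

\begin{proof}
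Let $g=\exp X$, where $X$ is supported in $K=[-s,s]^n$ with $s<1$. Let $u_t$ be the
flow of a vector field with compact support in $O$ that equals $\partial_n$
near~$K$.

Let $t>0$ be small. There is a diffeomorphism $w$, belonging to a flow with
compact support in $O^+$, such that
\[ w(K)\subseteq K\cap\{x_n<t\}. \]
Namely, take $w=\exp(-\chi\partial_n)$, where $\chi\in C_c^\infty(O^+)$ is
nonnegative and equals $1$ on $K\cap\{x_n\geq t/2\}$. Then
$u_t^{-1}w(K)\subseteq O^-$, so $u_t^{-1}wgw^{-1}u_t$ fixes $y$. In other words,
$wgw^{-1}$ fixes $u_ty$. Since $wy=y$, it follows that
\[ \|gy-y\|=\|wgw^{-1}y-y\|\leq2\|u_ty-y\|. \]
The right hand side tends to $0$ with~$t$.
\end{proof}

\begin{Theorem}{\rm(Main theorem)}\label{main}
Let $M$ be a closed connected manifold of dimension $n\geq2$. Then every
continuous action of $\Diff(M)_0$ by affine isometries on a uniformly convex
Banach space has a fixed point.

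More precisely, there is a finite set $S_M\subseteq\Diff(M)_0$, and for each
modulus $\eta$ a constant $C$, with the following property. For every continuous
action on a space $E$ with modulus $\eta$ and every $x\in E$, there is a fixed
point $z$ with
\[ \|z-x\|\leq C\max_{s\in S_M}\|sx-x\|. \]
\end{Theorem}

\begin{proof}
Let $U$ be an open round ball about $0$ whose closure lies in $B$. Choose open
embeddings $\iota_1,\ldots,\iota_m\colon\R^n\to M$ such that the sets
$U_j:=\iota_j(U)$ cover $M$. Each $\iota_j$ induces an embedding of $\Gamma$ in
$\Diff(M)_0$. Let $S_M$ be the union of the $m$ images of~$S$.

Fix an action on $E$ and a point $x$, and put $\delta:=C_0\disp_{S_M}(x)$. Let
$F_j$ be the set of $U_j$-fixed points. It is closed and convex. By
Theorem~\ref{local} and Proposition~\ref{dense}, it contains a point within
distance $\delta$ of~$x$.

Let $x_0:=x$, and let $x_j$ be the point of $F_j$ nearest to $x_{j-1}$. We claim
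that $x_j$ is $W_j$-fixed, where $W_j:=U_1\cup\cdots\cup U_j$ and
$W_0:=\emptyset$. Suppose that $x_{j-1}$ is $W_{j-1}$-fixed. A flow with compact
support in $W_{j-1}\setminus\overline{U_j}$ commutes with all flows supported in
$U_j$, so it preserves $F_j$. It also fixes $x_{j-1}$. By uniqueness of the
nearest point, it fixes $x_j$. Thus $x_j$ is both $U_j$-fixed and
$(W_{j-1}\setminus\overline{U_j})$-fixed.

Every point of $W_{j-1}\cap\partial U_j$ lies in a chart $O\subseteq W_{j-1}$ in
which $\partial U_j$ is the hyperplane $\{x_n=0\}$. By Lemma~\ref{remove}, the
point $x_j$ is $O$-fixed. These charts, together with $U_j$ and
$W_{j-1}\setminus\overline{U_j}$, cover $W_j$. This proves the claim.

Hence $z:=x_m$ is fixed by all flows on $M$, and therefore by $\Diff(M)_0$.
Finally, $\|x_j-x_{j-1}\|\leq\|x_{j-1}-x\|+\delta$, so that
$\|x_j-x\|\leq2\|x_{j-1}-x\|+\delta$. This gives $\|z-x\|\leq2^m\delta$.
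\end{proof}

\section{Applications}\label{sec:appl}

In Subsection~\ref{sub:var}, we apply the main theorem to non-isometric actions
and to related groups. Subsection~\ref{sub:yu} treats finitely generated groups.
In Subsection~\ref{sub:sharp}, we show that the assumptions on $M$ and $E$ cannot
be dropped.

\subsection{Superreflexive spaces and related groups}\label{sub:var}

Here $M$ is closed, connected and of dimension at least two. Recall that a Banach
space is \emph{superreflexive} if it has an equivalent uniformly convex norm.

\begin{Corollary}{\rm(Uniformly bounded actions, finite regularity)}
Let $k\in\{1,2,\ldots,\infty\}$, and let $\Diff^k(M)_0$ be the identity component
of the group of $C^k$-diffeomorphisms, with the $C^k$-topology. Every continuous
affine action of $\Diff^k(M)_0$ on a superreflexive space, with uniformly bounded
linear part, has a fixed point.
\end{Corollary}

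\begin{proof}
A uniformly bounded group of operators on a superreflexive space preserves an
equivalent uniformly convex norm (\cite[Prop.~2.3]{BFGM07}). So we may assume that
the action is isometric. The inclusion $\Diff(M)_0\to\Diff^k(M)_0$ is continuous
with dense image, and Theorem~\ref{main} applies.
\end{proof}

\begin{Remark}(Spectral gap)
For a continuous linear isometric representation of $G=\Diff(M)_0$ on a uniformly
convex space $E$, Theorem~\ref{main} bounds the distance from $v$ to $E^G$ by
$C\max_{s\in S_M}\|\pi(s)v-v\|$. Thus $G$ has the Banach property
$(\mathrm{T}_E)$ of \cite{BFGM07}, with one finite Kazhdan set for all such~$E$.
\end{Remark}

\begin{Corollary}{\rm(The full diffeomorphism group)}
The group $\Diff(M)$ has property $\mathrm{F}_E$ for all uniformly convex $E$ if
and only if the mapping class group $\pi_0(\Diff(M))$ does.
\end{Corollary}

\begin{proof}
The property passes to quotients. Conversely, in a continuous action of
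$\Diff(M)$, the fixed points of $\Diff(M)_0$ form a nonempty closed affine
subspace. This is again a uniformly convex space, and the mapping class group acts
on it.
\end{proof}

\subsection{Finitely generated groups}\label{sub:yu}

\begin{Corollary}{\rm(Yu's question)}
Let $U$ be a nonempty open subset of a manifold of dimension at least two. Then
there is a finitely generated group of diffeomorphisms with compact support in $U$
which has no proper affine isometric action on any uniformly convex Banach space.
\end{Corollary}

\begin{proof}
Transplant $\Gamma$ to a chart in $U$. Its subgroup $\Gamma_0$ is infinite by
Proposition~\ref{dense}, and it fixes a point in every action by
Theorem~\ref{local}.
\end{proof}

\subsection{The hypotheses of the main theorem}\label{sub:sharp}

\begin{Example}(The circle)
We recall the action used in \cite{Na02}. The group $\Diff(\bS^1)_0$ acts on
measurable functions on $\bS^1\times\bS^1$, where $\bS^1=\R/2\pi\Z$, by
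\[ (g^{-1}\xi)(x,y):=\sqrt{g'(x)g'(y)}\,\xi(gx,gy). \]
This action is isometric on $L^2$. The function
$\kappa(x,y):=|\sin\frac{x-y}2|^{-1}$ is not square integrable, but $g\kappa-\kappa$
lies in $L^2$ and depends continuously on $g$. We obtain a continuous action on
the affine Hilbert space $\kappa+L^2$. The M\"obius group fixes $\kappa$ and is
transitive off the diagonal, so a fixed point must be a multiple of $\kappa$,
hence equal to $\kappa$. But only M\"obius transformations fix $\kappa$. Thus
Theorem~\ref{main} fails in dimension one.
\end{Example}

\begin{Example}(Reflexive spaces)
Uniform convexity cannot be replaced by reflexivity and strict convexity. To see
this, we use a sum of $L^p$-spaces as in \cite{BG05}. Let $M$ be closed, connected
and of positive dimension, with a smooth positive probability measure $\nu$. The
group $\Diff(M)_0$ acts isometrically on $L^p(M,\nu)$ by
\[ \pi_p(g)f:=\Big(\frac{d\,g_*\nu}{d\nu}\Big)^{1/p}f\circ g^{-1}. \]
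There are no nonzero invariant vectors, because $\Diff(M)_0$ preserves no
probability measure on $M$. The $\ell^2$-sum $E$ of these spaces over
$p=2,3,\ldots$ is reflexive and strictly convex. Locally uniformly in $g$, we have
$\|\pi_p(g)1-1\|_p=O(1/p)$. Hence
\[ g\,(f_p)_p:=\big(\pi_p(g)(f_p+1)-1\big)_p \]
defines a continuous action on $E$. A fixed point would have $f_p=-1$ for all $p$,
and this sequence does not lie in~$E$.
\end{Example}

\begin{Example}(Open manifolds)
The group $\Diff_c(\R^n)_0$ acts on the affine Hilbert space $1+L^2(\R^n)$ of
half-densities. The only invariant measurable half-density is $0$, which does not
lie in this space. So compactness of $M$ is needed as well.
\end{Example}

\end{document}
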